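\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Topological numbers of quasiperiodic functions and the unsolvability of the general Novikov problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for four or more quasiperiods no algorithm separates the topologically regular case of the Novikov problem from the chaotic one. This is true for one fixed algebraic direction of planes and one fixed family $f_0+tf_1$ of trigonometric polynomials with rational $t$. In the same family the topological numbers of stable regular level lines exceed every computable bound. We reduce level lines to planar networks (Chapter 1), build a network which simulates a machine (Chapter 2), and describe the level lines in both outcomes of the computation (Chapter 3).
\end{abstract}

\section*{Introduction.}

In a strong magnetic field the electrons of a normal metal follow plane sections of the Fermi surface. In a modulated 2D electron gas the cyclotron orbits drift along the level lines of an averaged potential. In both cases the conductivity depends on the open level lines of a quasiperiodic function, as explained by Maltsev and Novikov in \cite{MN}. Such a function is the restriction of a smooth function $f(\theta)$ on ${\mathbb T}^N={\mathbb R}^N/{\mathbb Z}^N$ to a plane in ${\mathbb R}^N$. The general Novikov problem asks for the global geometry of its open level lines. We always consider all planes of a given direction $\xi$ together.

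\medskip
{\bf Definition 1.} {\it A non-singular open level line is topologically regular if it lies in a straight strip and passes through it. Otherwise it is chaotic.}

\medskip
{\bf Definition 2.} {\it Let $m\in{\mathbb Z}^N$ be indivisible and not orthogonal to $\xi$. The pair $(f,\xi)$ is stably regular at the level $c$, with topological numbers $m$, if the following holds for some $C$ and all $(f',\xi',c')$ close to $(f,\xi,c)$. In every plane of direction $\xi'$ in which the level $f'=c'$ is non-singular, open level lines exist and are topologically regular, and $m\cdot\theta$ varies by at most $C$ along each level line.}
\medskip

Let us recall what is known. For $N=3$ the problem was posed in \cite{N82}, and the stable regular picture was established by Zorich \cite{Z} and Dynnikov \cite{D}. The numbers $m$ were introduced as observable quantities in \cite{NM} and carried over to modulations in \cite{M04}. For $N=4$, Novikov \cite{N99} and Dynnikov and Novikov \cite{DN} showed that open lines are regular for an open dense set of functions and directions. For any $N$, the levels having an unbounded component in some plane form a closed interval $[\epsilon_1,\epsilon_2]$, which may be a point \cite{DMN,M23}. Recent work treats symmetric bilayer potentials, for which it is a point \cite{M24,M26}.

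These results do not tell which case occurs for a given potential. The absence of a general classification for $N\ge4$ is stressed in \cite{MN}. We show that an effective classification does not exist.

Put $\alpha=(\sqrt5-1)/2$, and let $F_1=F_2=1,F_3=2,\dots$ be the Fibonacci numbers. Let $\xi_N$ be spanned by
$$(1,\alpha,0,0,\gamma_5,\dots,\gamma_N),\qquad(0,0,1,\alpha,0,\dots,0),$$
where $1,\alpha,\gamma_5,\dots,\gamma_N$ are real algebraic numbers, linearly independent over ${\mathbb Q}$. This direction contains no non-zero integer vector and lies in no integer hyperplane. Fix an undecidable recursively enumerable set $W\subset{\mathbb N}$. For $j\in W$ let $T(j)$ be the running time on input $j$ of the machine for $W$ chosen in Chapter 2.

\medskip
{\bf Theorem 1.} {\it For every $N\ge4$ there are trigonometric polynomials $f_0,f_1$ on ${\mathbb T}^N$ with computable coefficients, and a computable sequence of rational numbers $t_j$, such that $f=f_0+t_jf_1$ has the following properties in the planes of direction $\xi_N$.

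1) If $j\in W$, then $(f,\xi_N)$ is stably regular on an interval of levels, with topological numbers
$$m=(0,0,F_{k-1},-F_k,0,\dots,0),\qquad k\ge T(j).$$
Moreover $0\le\epsilon_1<\epsilon_2\le6\alpha^{2k}$.

2) If $j\notin W$, then $\epsilon_1=\epsilon_2=0$. For each $c\ne0$ all components of the level $f=c$ have uniformly bounded size. The level $f=0$ contains a chaotic line in some plane.}

\medskip
{\bf Corollary.} {\it No algorithm decides, given $t\in{\mathbb Q}$, whether $(f_0+tf_1,\xi_N)$ is stably regular at some level, or whether $\epsilon_1<\epsilon_2$. For the stably regular members of the family, no computable function of $t$ bounds the topological numbers from above, and no positive computable function bounds $\epsilon_2-\epsilon_1$ from below.}
\medskip

Indeed, either algorithm would decide $W$. Either bound would give a computable bound for $T(j)$, which also decides $W$.

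Several ingredients come from elsewhere. The encoding of register machines \cite{Mi} by fractions is due to Conway \cite{C}. Running a computation at all scales of an aperiodic structure goes back to the domino problem \cite{R}. Fibonacci numbers are detected by conditions on fractional parts in \cite{BK}, and undecidability for such codings is studied in \cite{AK}. Related results are known for phase diagrams of spin systems \cite{BCW} and for planar billiards \cite{MR}. The difficulties specific to our problem are that level lines cannot cross, that the potential has no distinguished origin, and that halting must produce a picture stable under rotations of the plane.

\section{Quasiperiodic networks and a criterion of topological stability.}

Except in Lemma 2 and at the end of the proof of Theorem 1, we take $N=4$. A plane of direction $\xi_4$ has the form
$$\theta=(x,\ u_0+\alpha x,\ y,\ v_0+\alpha y).$$
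Divide it into unit cells centered at the points $(x,y)\in{\mathbb Z}^2$. The column $x$ has the {\it phase} $u(x)=u_0+\alpha x$ and the row $y$ has the phase $v(y)=v_0+\alpha y$, both reduced to $[-1/2,1/2)$. The phases visit every interval with bounded gaps. Writing $\|\cdot\|$ for the distance to ${\mathbb Z}$, we have the classical relations
\begin{equation}\label{fib}
F_n\alpha-F_{n-1}=(-1)^{n+1}\alpha^n,\qquad
\|d\alpha\|\ge\alpha^{n-1}\quad(0<|d|<F_n).
\end{equation}

{\bf Definition 3.} {\it A network is a ${\mathbb Z}^2$-periodic plane graph with finitely many edges in each cell. Each edge carries a finite list of trigonometric polynomials $w(u,v)$, repeated periodically. Its weight in the cell $(x,y)$ is the least of the numbers $w(u(x),v(y))$. For $c>0$, $\Gamma_c$ is the subgraph of edges of weight $\ge c$, and $\Gamma_0$ is the subgraph of edges of positive weight. Their components are called clusters.}

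\medskip
{\bf Lemma 1.} {\it Let the polynomials of a network depend affinely on $t\in[0,1]$. After a slight redrawing of the network there is a trigonometric polynomial $f=f_0+tf_1$ with the following properties in every plane, for $c<1$.

a) $f>c$ along every path whose weights exceed $c$.

b) If $c>0$, every connected subset of $\{f\ge c\}$ is within Hausdorff distance 2 of a connected subgraph of $\Gamma_c$.

c) If no listed polynomial vanishes in any cell, the level $f=0$ is non-singular, and the component of $\{f>0\}$ containing a cluster of $\Gamma_0$ is homotopy equivalent to that cluster.}

\medskip
{\bf Proof.} Redraw the network on a fine grid $Q^{-1}{\mathbb Z}^2$. Vertices become small trees of weight 1. Each edge becomes a path whose grid edges carry the polynomials of its list one by one, the remaining ones having weight 1. Unused grid edges get weight $-1$.

Now each grid edge $e$ of the central cell has one polynomial $w_e$. Let $(x_e,y_e)$ be its midpoint and put $G_e=w_e(\theta_2-\alpha x_e,\theta_4-\alpha y_e)$. Choose trigonometric polynomials $\chi_e(\theta_1,\theta_3)$ equal to 1 at this midpoint and to 0 at the others, with zero gradient at all midpoints. Put
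$$H=\sum_e\chi_e\Big[G_e-\frac{\alpha}{2\pi}\big(\sin2\pi(\theta_1-x_e)\,\partial_2G_e+\sin2\pi(\theta_3-y_e)\,\partial_4G_e\big)\Big],$$
$$f=\Lambda(\cos2\pi Q\theta_1+\cos2\pi Q\theta_3)+H .$$
In a plane we have $\partial_x=\partial_1+\alpha\partial_2$ and $\partial_y=\partial_3+\alpha\partial_4$. Hence the midpoint of every grid edge is a critical point of $H$, and the value of $H$ there is the weight of the edge.

At distance $s$ from the midpoint, the first term of $f$ is at least $8\Lambda Q^2s^2$ on the edge and at most $-8\Lambda Q^2s^2$ on the dual edge, while $H$ changes by $O(s^2)$. For a large integer $\Lambda$, therefore, $f$ is at least the weight on the edge and at most the weight on the dual edge. This gives a). It also gives b), because a connected subset of $\{f\ge c\}$ cannot meet a dual edge of weight less than $c$.

Finally, $f/\Lambda$ is $C^2$-close to $\cos2\pi Qx+\cos2\pi Qy$. Its only critical points near the zero level are the saddles at the midpoints, and each is resolved according to the sign of the weight. This gives c). $\square$

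\medskip
For a closed ${\mathbb Z}^N$-periodic set $X\subset{\mathbb R}^N$, let $X_\infty$ be the union of the unbounded components of its sections by the planes of direction $\xi$. We use a standard compactness fact. If continua through points $\theta_i\to\theta$ lie in converging planes and their diameters tend to infinity, then the limit of a subsequence contains an unbounded connected set through $\theta$. In particular $X_\infty$ is closed.

An {\it $m$-labelling} of $X$ is a locally constant function $\lambda:X_\infty\to{\mathbb Z}$ such that $\lambda(\theta+{\bf n})=\lambda(\theta)+m\cdot{\bf n}$ for all ${\bf n}\in{\mathbb Z}^N$.

\medskip
{\bf Lemma 2.} {\it Let $m$ be indivisible and not orthogonal to $\xi$, and let $c_-<c_+$. If $\{f\ge c_-\}$ and $\{f\le c_+\}$ have $m$-labellings, then $(f,\xi)$ is stably regular with topological numbers $m$ at every $c\in(c_-,c_+)$.}

\medskip
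{\bf Proof.} By compactness, each labelling extends to a periodic open neighborhood of the corresponding set $X_\infty$, with $\lambda-m\cdot\theta$ bounded. There is $r$ such that, for all $(f',\xi',c')$ near $(f,\xi,c)$, every continuum of diameter $\ge r$ in a plane section of $\{f'\ge c'\}$ lies in the first neighborhood. Otherwise the compactness fact would give a point of $X_\infty$ outside it. The same holds for $\{f'\le c'\}$ and the second neighborhood. Thus $m\cdot\theta$ varies by at most a constant $C$ on every component of these sections, and so on every level line.

Take a plane in which the level is non-singular, with linear coordinates $s$ and $z=m\cdot\theta$. No curve avoiding the level joins the sides $z=\pm C$ of the rectangle $|s|\le a$, $|z|\le C$. Hence some level arc joins its other two sides. Only finitely many level lines meet the segment $s=0$, $|z|\le C$. Letting $a\to\infty$, we see that one of them is open.

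It remains to exclude an open line $\gamma$ with both ends going the same way, say to $s=+\infty$. Let $\ell$ be its label in the first labelling. Long arcs with this label lie in a fixed strip. Let ${\cal N}(a,b)$ be the number of components of the level in the slab $a\le s\le b$ which have label $\ell$ and join its sides.

Choose $a$ with $\gamma\subset\{s>a\}$. Choose $b$ so large that each of these components continues to infinity in $\{s\ge a\}$. We may assume that both sides of the slab are transversal to the level. There are arbitrarily large shifts $s\mapsto s+\tau$ which are arbitrarily close to integer vectors ${\bf n}$. For them $m\cdot{\bf n}=0$, so they preserve labels, and ${\cal N}(a+\tau,b+\tau)={\cal N}(a,b)$. But for large $\tau$ the shifted slab is crossed by all the ${\cal N}(a,b)$ infinite arcs and also by both ends of $\gamma$. This is a contradiction. $\square$

\medskip
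Let us now explain how labellings will be found. Let $k$ be large and even, and put
$$\eta=\alpha^k,\qquad m=(0,0,F_{k-1},-F_k).$$
For a row $Y$ write $v_0+\alpha Y=p+v(Y)$ with $p\in{\mathbb Z}$, and call $F_{k-1}Y-F_kp$ its {\it index}. Fix a closed interval $J\subset[-2\eta,2\eta]$ of length $1.1\eta$. A row is {\it marked} if its phase lies in $J$. By (\ref{fib}), every integer is the index of one or two marked rows. If there are two, they are $Y$ and $Y'=Y+F_k$, with $v(Y')=v(Y)-\eta$. If there is one, we put $Y'=Y$.

\medskip
{\bf Lemma 3.} {\it Suppose that for some $R$ the following holds in every plane.

{\rm(W1)} No connected subset of $X$ meets both lines $y=Y\pm R$, where $Y$ is a marked row.

{\rm(W2)} No unbounded connected subset of $X$ lies in a band $Y-R\le y\le Y'+R$, where $Y,Y'$ are the marked rows of one index.

Then $X$ has an $m$-labelling.}

\medskip
{\bf Proof.} Say that an unbounded component is above the row $Y$ if it lies in $y>Y-R$, and below it if it lies in $y<Y+R$. By (W1) and (W2), for each index $\ell$ exactly one of these alternatives holds, and it is the same for $Y$ and $Y'$.

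Let $\lambda(\theta)$ be the largest index for which the component of $\theta$ is above. It is finite, and $\lambda-m\cdot\theta$ is bounded, because $m\cdot\theta=\eta y+{\rm const}$ on the plane and $m\cdot\theta=\ell-F_kv(Y)$ on a row of index $\ell$. The rule for integer shifts is clear.

Let $\theta_i\to\theta$ in $X_\infty$, and let the components of $\theta_i$ be above the rows of index $\ell$. Along a subsequence one of these rows has fixed $(Y,p)$. It is still marked in the limit plane, since $J$ is closed. The component of $\theta$ contains an unbounded connected subset of $\{y\ge Y-R\}$, so by (W2) it is not below $Y$. Thus being above is a closed condition. So is being below, and $\lambda$ is locally constant. $\square$

\section{A quasiperiodic network which computes.}

We begin with the program. By \cite{Mi}, $W$ is the halting set of a register machine. Its instructions either increase a register, or test a register and decrease it if it is non-zero. We arrange the following.
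\begin{itemize}
\item The machine starts in a state $q_0$ with $j$ in the first register and the others empty.
\item If it halts, it does so in a state $q_*$ with the same contents of the registers.
\item No instruction leads from a state directly to itself.
\item Its last action is a loop emptying an auxiliary register.
\end{itemize}

Denote the states and the registers $p_1,p_2,\dots$ by distinct odd primes, and let $q_\dagger$ be one more odd prime. A configuration is encoded by the product of its state and of the powers of the $p_i$ given by the registers. Form the list $\rho_1,\dots,\rho_L$ of the following fractions, in this order:
\begin{enumerate}
\item $q_\dagger/4$, and $q_\dagger/(2p)$ for each state or register prime $p\ne p_1$;
\item $q_0/2$;
\item $q'p/q$ for each instruction ``in state $q$ increase $p$ and go to $q'$'', and the pair $q'/(qp)$, $q''/q$ for each instruction ``in state $q$ decrease $p$ and go to $q'$, or go to $q''$ if $p$ is empty''.
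\end{enumerate}
Let $B$ be their common denominator and put $K=B+1$. Take a new prime $P$ so large that the numbers $r_i=\rho_iP^{-i}=a_i/b_i$ satisfy
$$\frac1{K+5}\ge r_1>r_2>\dots>r_L .$$
Let $g(n)$ be the largest integer among the numbers $nr_i$, if there is one. Put $h=h_j=q_*p_1^{\,j}P^{L'}$, where $L'\ge L$ is fixed below. Call $n$ {\it successful} if its orbit under $g$ contains $h$.

\medskip
{\bf Lemma 4.} {\it An even successful number exists if and only if $j\in W$, and then it is at least $T(j)$. For every $j$ there are arbitrarily large successful numbers. All successful numbers are divisible by $P^L$, and $g(h)$ is undefined.}

\medskip
{\bf Proof.} If $i$ is the first index with $n\rho_i$ an integer, then $g(n)=nr_i$ when $P^i$ divides $n$, and $g(n)$ is undefined otherwise. So $g$ executes the list while consuming powers of $P$.

Let $n$ be even and successful. The prime $q_\dagger$ can never be removed, so no fraction of the first group applies to $n$. Hence $g(n)$ encodes an initial configuration, and the orbit follows the machine. It can reach $h_j$ only if the input is $j$ and $j\in W$. Conversely, for $j\in W$ take $n=2p_1^{\,j}P^e$ with the appropriate $e$. The orbit is strictly decreasing, so $n\ge T(j)$.

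Starting inside the last loop gives arbitrarily large successful numbers for any $j$. The exponent of $P$ decreases along an orbit and ends at $L'$. No fraction applies to $h$. $\square$

\medskip
The network will compare powers of $|u|$ and $|v|$, which we must approximate by trigonometric polynomials. Fix $M$ with $2Mr_L\ge K+4$. Let $\pi^2\omega(u)$ be the Taylor polynomial of degree $M$ of $\arcsin^2\!\sqrt z$, evaluated at $z=\sin^2\pi u$. Its coefficients are positive. So $U=\sqrt{\omega(u)}$ increases with $|u|$ and satisfies
$$\tfrac2\pi|u|\le U\le|u|,\qquad U=|u|\,(1+O(|u|^{2M})).$$
Put also $V=\sqrt{\omega(v)}$.

The remaining constants are chosen in this order: a large integer $D\ge K+6$, specified in Chapter 3; a small rational $\delta$; and $L'$ so large that $\alpha^{h_j}<\delta/2$ for all $j$. Below, $o(1)$ denotes quantities tending to zero with $\delta$. Let $t=t_j$ be a computable rational number in $(0.9\,\alpha^{2h},1.1\,\alpha^{2h})$.

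Each cell has a top terminal $Z_{+1}$ and a bottom terminal $Z_{-1}$. Each is joined to the middle of the corresponding side by an edge with the polynomial $V^2/4$. We call these edges {\it links}; they connect vertically adjacent cells.

Each cell also has two horizontal {\it lanes} $\nu=\pm1$, the lane $-1$ being the lower one. The lane $\nu$ is directed along $-\nu$ on the $x$-axis. It has an {\it entry} terminal and an {\it exit} terminal on the vertical sides, shared with the neighboring cells.

The terminals are joined by the following chords, for all $\nu,\sigma=\pm1$ and $i\le L$. An inequality $w'>w''$ means that $w'-w''$ belongs to the list of the chord.
\begin{itemize}
\item {\it Vertical passage}, from $Z_{-1}$ to $Z_{+1}$: \ $V^2>2U^2$.
\item {\it Horizontal passage}, from the entry to the exit of $\nu$: \ $U^2>2V^2$, and $(U^{2b_i}-V^{2a_i})^2>U^{4b_i}V^{2K}$ for all $i$.
\item {\it Capture}, from $Z_{-\nu\sigma}$ to the exit of $\nu$: \ $(U^2-V^2)^2<V^{2K+8}$ and $(*)$.
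\item {\it Turn} number $i$, from the entry of $\nu$ to $Z_{\nu\sigma}$: \ $(U^{2b_i}-V^{2a_i})^2<U^{4b_i}V^{2K}$ and $(*)$.
\item {\it Stop}, from the entry of $\nu$ to $Z_{+1}$: \ $t/2<V^2<2t$, $V^2>2U^2$, $\sin2\pi v>0$.
\item {\it Gate}, from the left terminal of the lower lane to $Z_{-1}$: \ $0.36\,U^{2D}<V^2<4U^{2D}$, $\sin2\pi v<0$, $V^2<\delta^2$.
\end{itemize}
Here $(*)$ stands for $\sin2\pi v>0$, $\sigma\sin2\pi u>V^2$, $V^2<\delta^2$.

Chords are drawn so that they cross only when their endpoints interlace. At a crossing we put a vertex, and every resulting segment carries the whole list of its chord. We obtain a network depending affinely on $t$. Lemma 1 gives $f_0$ and $f_1$, which have computable coefficients and do not depend on $j$.

A capture requires $U=V(1+o(1))$, and the turn number $i$ requires $U=V^{r_i}(1+o(1))$. Hence the chords present in one cell of $\Gamma_0$, if any, form one of the following sets:
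\begin{itemize}
\item the vertical passage, possibly with the two stops;
\item the two horizontal passages, or the gate, or all three;
\item two captures with the same $\sigma$;
\item two turns with the same $\sigma$ and $i$.
\end{itemize}
No two chords of one set cross. So the added vertices create no connections in $\Gamma_c$ for $c\ge0$.

A {\it wire} is a maximal path made of vertical passages and links, or of horizontal passages of one lane. The other chords are {\it arrows} between wires, directed as written above. Wires of the lower lane in rows with $v<0$ are called {\it sources}. Sources have no incoming arrows, and their outgoing arrows are exactly the gates.

\medskip
{\bf Lemma 5.} {\it A wire which is not a source has at most one outgoing arrow.}

\medskip
{\bf Proof.} For a horizontal wire such an arrow is a turn or a stop at its downstream end. For a vertical wire it is a capture at one of its ends. Suppose that both ends are captures, $d$ rows apart. Both rows have $v=|u|+O(|u|^{K+3})$, so $\|d\alpha\|=O(|u|^{K+3})$. Take an even $n$ with $|u|/2<\alpha^n\le1.4|u|$. By (\ref{fib}), $d>F_n$. The row $F_n$ above the lower end has $|v|<0.6|u|$, so it has no vertical passage. This is a contradiction. $\square$

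\medskip
The next two lemmas show that arrows execute the program. The number $n$ is stored in a wire as a phase of size $\alpha^n$.

\medskip
{\bf Lemma 6.} {\it In any plane, suppose that a path of arrows in $\Gamma_0$ begins with a gate and reaches a stop. Then the column of the gate has $|u|=\alpha^n(1+o(1))$, where $n$ is even and successful.}

\medskip
{\bf Proof.} {\it Vertical step.} Let a vertical wire start in a cell $(x,y)$ with
\begin{equation}\label{fine}
|v(y)|\le|u(x)|^{K+4}.
\end{equation}
Let it run in the direction $\kappa=\pm1$ and end with a capture $d$ rows further. Then $\|d\alpha\|=|u|(1+o(1))$. Let $F_n\le d<F_{n+1}$. By (\ref{fib}), $\alpha^n\le\|d\alpha\|$. So the row $y+\kappa F_n$ has no vertical passage, and $d=F_n$. Since $v>0$ at a capture, $\kappa=(-1)^{n+1}$.

The capture leads into the lane $\nu=\kappa\sigma$, where $\sigma={\rm sign}\,u(x)$. For the new row and for the column $x_0=x-\nu F_n$ we obtain
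\begin{equation}\label{state}
v=\alpha^n+O(\alpha^{(K+4)n}),\qquad u(x_0)=O(\alpha^{(K+3)n}).
\end{equation}

{\it Horizontal step.} The lane runs towards $x_0$ through the columns $x_0+\nu d$, $F_n>d>0$. There $|u|\ge\alpha^{n-1}(1-o(1))$, so $U^2-2V^2\ge\alpha^{2n}/2$. At $x_0$ there is neither a horizontal passage nor a turn.

Call $d$ {\it $i$-critical} if $|U^{2b_i}-V^{2a_i}|\le2U^{2b_i}V^K$ in its column. The lane passes every column which is not critical. For an $i$-critical $d$ we have $U=V^{r_i}(1+O(V^K))$. By (\ref{state}) and the choice of $M$, this gives
\begin{equation}\label{crit}
\|d\alpha\|=\alpha^{nr_i}+O(\alpha^{Kn}).
\end{equation}
Suppose that $nr_i$ is an integer. At $d=F_{nr_i}$ we have $V^{2a_i}/U^{2b_i}=1+O(\alpha^{(K+2)n})$, so the turn is present and the passage is absent. No other $d$ is $i$-critical, because then $\|(d\pm F_{nr_i})\alpha\|\ge\alpha^{n+1}$ by (\ref{fib}), contrary to (\ref{crit}).

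Suppose now that the wire ends with the turn number $i$, and that the next vertical wire ends with a capture. Condition (\ref{fine}) holds for that wire, since $r_i\le1/(K+5)$. The vertical step gives $|u|=\alpha^{n'}(1+o(1))$ with an integer $n'$. The denominator of $nr_i$ is bounded, so $n'=nr_i$ and $d=F_{n'}$. The lane was not interrupted earlier, so $n'=g(n)$.

If instead the wire ends with a stop, then $t/2<V^2<2t$. This forces $n=h$, since $\alpha^{-2}>2.6$.

At a gate (\ref{fine}) holds and $\kappa=-1$. So the first $n$ is even, and the lemma follows by induction. $\square$

\medskip
{\bf Lemma 7.} {\it There is a constant $A$, independent of $D,\delta,j$, with the following property. Let $n$ be successful, and let $|u(x_0)|$ and $|v(y)|$ be at most $\alpha^{(K+4)n}$. For each $\nu=\pm1$ there is a path which leaves the cell $(x_0+\nu F_n,y)$ vertically, in the direction $(-1)^{n+1}$, and ends with a stop in the column $x_0$. It stays in rows within $2F_n$ of $y$. All its weights, except possibly that of the first link, exceed $\alpha^{An}$. The two paths end at the same terminal.}

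\medskip
{\bf Proof.} Put $\kappa=(-1)^{n+1}$. The rows strictly between $y$ and $y+\kappa F_n$ have $V^2-2U^2\ge\alpha^{2n}/2$. In the row $y+\kappa F_n$ we have $v>0$ and $U^2-V^2=O(\alpha^{(K+5)n})$. So the wire is captured there into the lane $\nu$, and (\ref{state}) holds.

We claim that no $d$ is $i$-critical when $nr_i$ is not an integer. Since $P^L$ divides $n$, we have $nr_i=e/B$ with an integer $e$. The number $\beta=\|d\alpha\|$ belongs to ${\mathbb Z}[\alpha]$, and its conjugate is $O(\alpha^{-n})$. The positive units of this ring are the powers of $\alpha$, so $\beta^B\ne\alpha^e$. The conjugate of $\beta^B-\alpha^e$ is $O(\alpha^{-Bn})$, and its norm is a non-zero integer. Hence
$$|\beta^B-\alpha^e|\ge{\rm const}\cdot\alpha^{Bn}.$$
This contradicts (\ref{crit}), because $K=B+1$ and $n$ is large.

If $n=h$, there are thus no critical columns. The lane reaches $x_0$, where the stop is present. Otherwise it reaches the column $x_0+\nu F_{g(n)}$ and turns in the direction $\nu\sigma=(-1)^{g(n)+1}$. The hypotheses now hold for $g(n)$, since $n\ge(K+5)g(n)$, and we continue by induction.

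The rows visited do not depend on $\nu$, and $F_n+F_{g(n)}+\dots\le2F_n$. Every inequality used holds with a margin bounded below by a fixed power of $\alpha^n$. For a column that is not $i$-critical, for example, the margin is at least $3U^{4b_i}V^{2K}$. $\square$

\medskip
{\bf Lemma 8.} {\it Let $0<c<1$, and consider the part of $\Gamma_c$ lying in a set of consecutive rows. Suppose that no gate of this part begins a path of arrows reaching a stop. Then the horizontal sizes of its clusters are bounded by a constant depending only on $c$.}

\medskip
{\bf Proof.} At $u=0$ all chords except vertical passages and stops have non-positive weight. So they are absent from $\Gamma_c$ in all columns with sufficiently small $|u|$. Such columns occur with bounded gaps. Call their vertical wires {\it roots}. A root has no outgoing arrow, and its incoming arrows are stops.

Consider a root together with all wires from which a path of arrows leads to it. By assumption this set contains no source. By Lemma 5, no arrow leaves it, and by definition no arrow enters it. So it is a whole cluster, and it contains only one root.

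A cluster crossing one of our columns contains a root in that column. Hence no cluster crosses two of them. $\square$

\section{The chaotic case and the topological numbers of the regular case.}

Let us prove Theorem 1. Fix $D\ge K+6$ such that $2D>A$ and $D>2(K+4)\max b_i$.

\medskip
{\bf Negative levels.} Let $c<0$. In a column with small $|u|$ all vertical passages and links have weight greater than $c$. The same is true for the horizontal passages in a row with small $|v|$. By Lemma 1a), every plane is cut into boxes of bounded size by curves on which $f>c$. So the components of the level $c$ are uniformly bounded, for every $j$.

\medskip
{\bf The case $j\notin W$.} Let $0<c<1$. The links of a row with $V^2<4c$ are absent from $\Gamma_c$, and such rows occur with bounded gaps. This bounds the vertical size of clusters. By Lemmas 4 and 6, no gate leads to a stop, so Lemma 8 bounds their horizontal size. By Lemma 1b), the components of $\{f\ge c\}$ are uniformly bounded. This covers all positive levels.

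Now take $u_0=0$. For fixed $u$, no listed polynomial vanishes identically in $v$. So, for all but countably many $v_0$, none of them vanishes in any cell, and Lemma 1c) applies.

The column $x=0$ is an infinite vertical wire of $\Gamma_0$. It has no outgoing arrows, and its incoming arrows are stops. As in Lemma 8, its cluster consists of the wires leading to it, each with exactly one outgoing arrow. So the cluster is a tree. The corresponding component $\Omega$ of $\{f>0\}$ is unbounded and simply connected, and all its boundary curves are open level lines.

Let $\gamma$ be a boundary curve to the right of the infinite wire. If $\gamma$ were topologically regular, its strip would be vertical. It would then separate the wire from all points with large $x$. But by Lemmas 4 and 7, $\Omega$ meets the columns $x=F_n$ for arbitrarily large $n$. So $\gamma$ is chaotic, and part 2) is proved for $N=4$.

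\medskip
{\bf The case $j\in W$.} Let $n_0$ be the least even successful number. Put
$$k=Dn_0\ge T(j),\qquad\eta=\alpha^k,\qquad R=2F_{n_0}+2,$$
$$c_-=0.09\,\eta^2,\qquad c_+=0.12\,\eta^2 .$$
By Lemma 6, a gate leading to a stop has weight less than $5\alpha^{2Dn}$ for some even $n\ge n_0$. So the argument of the previous case applies to all $c\ge5\eta^2$, and $[\epsilon_1,\epsilon_2]\subset[0,5\eta^2]$. It also follows that a gate of $\Gamma_{c_-}$ leading to a stop has $n=n_0$. Its row therefore satisfies
\begin{equation}\label{gate}
0.59\,\eta<|v|<2.01\,\eta .
\end{equation}

We shall apply Lemma 3 twice. For marked rows $Y,Y'$ of the same index, (\ref{fib}) gives two facts about the other rows between $Y-2R$ and $Y'+2R$.

(i) A row outside $[Y,Y']$ has $|v|>8\eta$. Indeed, its phase differs from $v(Y)$ or $v(Y')$ by at least $\alpha^{n_0+3}$.

(ii) A row strictly between $Y$ and $Y'$ has a phase differing from both $v(Y)$ and $v(Y')$ by at least $\eta/\alpha$. So its phase lies outside the interval
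$$\big(v(Y')-1.618\,\eta,\ v(Y)+1.618\,\eta\big).$$

\medskip
{\it The set $\{f\ge c_-\}$.} Take $J=[-0.55\eta,\,0.55\eta]$. The links of a marked row have weight less than $0.076\,\eta^2<c_-$. With Lemma 1b) this gives (W1).

If $Y\ne Y'$, then $v(Y)\ge0.45\eta$ and $v(Y')\le-0.45\eta$. By (i) and (ii), every row between $Y-2R$ and $Y'+2R$ has $|v|\le0.55\eta$ or $|v|\ge2.06\eta$. None of them satisfies (\ref{gate}). Lemmas 8 and 1b) give (W2).

\medskip
{\it The set $\{f\le c_+\}$.} Take $J=[-1.85\eta,\,-0.75\eta]$, and let $Y$ be marked. Call a column {\it fine} if $|u|\le\alpha^{(K+4)n_0}$. Fine columns occur with bounded gaps, and by (\ref{fib}) they are more than $2R$ apart.

In a column that is not fine, the horizontal passage of the row $Y$ has weight at least ${\rm const}\cdot\alpha^{4(K+4)n_0\max b_i}$. This exceeds $c_+$ by the choice of $D$.

Let $x_0$ be a fine column. In the cells $(x_0\pm F_{n_0},Y)$ we have $U^D=\eta(1+o(1))$. The gates there have weight at least $(0.75^2-0.36-o(1))\eta^2>c_+$. The links have weight at least $(0.75^2/4-o(1))\eta^2>c_+$. Since $n_0$ is even, Lemma 7 continues both gates downwards to a common terminal, with weights greater than $\alpha^{An_0}>c_+$.

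So the lower lane has a bypass at every fine column. We obtain a curve going from $x=-\infty$ to $x=+\infty$ inside the band $|y-Y|<R$, on which $f>c_+$. This gives (W1).

If $Y\ne Y'$, then $v(Y)\ge-0.85\eta$. By (i) and (ii), every row between $Y-2R$ and $Y'+2R$ has $|v|\ge0.75\eta$. In a column with $|u|\le\eta/10$, all links and vertical passages of these rows have weight greater than $c_+$. Such columns cut the band into bounded boxes by curves on which $f>c_+$. This gives (W2).

\medskip
By Lemmas 3 and 2, $(f,\xi_4)$ is stably regular at every level in $(c_-,c_+)$, with $m=(0,0,F_{k-1},-F_k)$. In particular $\epsilon_1<\epsilon_2$. Part 1) is proved for $N=4$.

\medskip
{\bf More quasiperiods.} For $N>4$ multiply $f_0$ and $f_1$ by
$$1+\frac1{100N}\sum_{i=5}^N\cos2\pi\theta_i .$$
Call the new function $\tilde f$. The projection to ${\mathbb R}^4$ maps each plane of direction $\xi_N$ bijectively onto a plane of direction $\xi_4$. The zero level is unchanged, and the other values change by less than one per cent. So part 2) and the bounds on $\epsilon_1,\epsilon_2$ remain true. Moreover,
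$$\{\tilde f\ge1.01c_-\}\subset\{f\ge c_-\},\qquad\{\tilde f\le0.99c_+\}\subset\{f\le c_+\}.$$
The labellings pull back to these sets, and Lemma 2 applies because $1.01c_-<0.99c_+$. Theorem 1 is proved. $\square$

\medskip
Let us finish with the meaning and the limits of the result. A trigonometric polynomial is a finite superposition of one-dimensional modulations, so $f$ may be taken as the effective potential of \cite{MN,M04}. In the drift approximation used there, case 1) is the regime of strongly anisotropic conductivity in which the numbers $m$ are observed. In case 2) that stable regime occurs at no energy. Theorem 1 shows that the choice between them cannot be computed from the parameters of the modulation.

The polynomials have high degree. The direction is also special: the basic wave vectors are parallel to two axes, and the proof uses the arithmetic of $\alpha$. The theorem therefore says nothing about the measure of the set of chaotic directions. It also leaves open whether the regular and chaotic cases can be separated algorithmically for $N=3$ and algebraic data.

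\end{document}
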